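\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\Eval}{\mathsf{Eval}}
\DeclareMathOperator{\Range}{Range}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\vol}{vol}

\title{Merlin--Arthur Proofs of Non-Isomorphism with Short Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph non-isomorphism has Arthur--Merlin proofs, in which the prover answers a random challenge. It is open whether it has \emph{Merlin--Arthur} proofs, in which the prover sends one message and sees no challenge, even if the message may be quantum. We prove, with no assumption, that for every $\varepsilon>0$ it has polynomial-time Merlin--Arthur proofs with $n^\varepsilon$ bits of advice, on infinitely many input lengths $n$. The protocol is sound at every length, and consecutive lengths at which it is complete are polynomially related. We are not able to remove the advice or the gaps.

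The result is a case of a general theorem on proving that a circuit has a large range. The theorem also covers code non-equivalence, tensor non-isomorphism, and the complement of the shortest vector problem with approximation factor $\sqrt{\nu/\log\nu}$ in dimension $\nu$.

The proof is a win-win argument. Either $\PSPACE$ has small circuits at a suitable length, or Merlin can exhibit a string together with a proof that it is incompressible. We show that such a string can replace Arthur's challenge.
\end{abstract}

\section{Introduction}

If two graphs are isomorphic, a permutation proves it. How can one prove that they are not? The protocol of Goldreich, Micali and Wigderson \cite{GMW91}, made public-coin by Goldwasser and Sipser \cite{GS86}, places graph non-isomorphism in $\AM$: Arthur sends a random challenge, and Merlin answers it. Such an exchange convinces only someone who trusts the challenge. A proof that can be written down once and checked by any reader with a coin would place the problem in $\MA$ \cite{BM88}. No such proof is known, and membership in the larger quantum class $\mathsf{QMA}$ is also a long-standing question \cite{AN02}.

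There are three known ways to do without the challenge. One can fix a good challenge as trusted advice, but this advice is longer than the input. One can generate challenges pseudorandomly, but this relies on unproven lower bounds against nondeterministic circuits \cite{KvM02,MV05}. Or one can run Babai's algorithm \cite{Bab16}, which takes quasipolynomial time.

Lattices present the same difficulty. In dimension $\nu$, the absence of short vectors has $\AM$ proofs for approximation factor $\sqrt{\nu/\log\nu}$ \cite{GG00}, while $\mathsf{NP}$ proofs are known only for factor $\sqrt\nu$ \cite{AR05}.

We take a fourth route. Merlin chooses the challenge himself, and proves that his choice is a fair one.

\subsection{Main Results}

A set $\mathcal N\subseteq\mathbb N$ is \emph{polynomially gapped} if, for some constant $k$, it meets the interval $[n,n^k]$ for all large $n$.

\begin{definition}\label{d:proofs}
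A promise problem has \emph{$\MA$ proofs with advice $a(n)$ on $\mathcal N$} if there are a probabilistic verifier $V$ running in time $\mathrm{poly}(n)$ and strings $\alpha_n$ with $|\alpha_n|\le a(n)$ such that, for all $n\ge2$ and all $x$ with $|x|\le n$:
\begin{enumerate}
\item If $x$ is a no-instance, then $\Pr[V(1^n,\alpha_n,x,\pi)=1]\le1/3$ for every $\pi$.
\item If $x$ is a yes-instance and $n\in\mathcal N$, then $\Pr[V(1^n,\alpha_n,x,\pi)=1]\ge2/3$ for some $\pi$.
\end{enumerate}
\end{definition}

Our main application is the following.

\begin{theorem}\label{t:gni}
For every $\varepsilon>0$, graph non-isomorphism has $\MA$ proofs with advice $n^\varepsilon$ on a polynomially gapped set. In particular, it belongs to $\mathrm{i.o.}\text{-}\MA/n^\varepsilon$.
\end{theorem}

The same then holds for $\mathsf{QCMA}$ and $\mathsf{QMA}$. To our knowledge, no polynomial-time non-interactive proof system for this problem, classical or quantum, was known to work on infinitely many lengths with advice shorter than the input.

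The proof uses little about graphs. Yes-instances give a circuit with a large range, and no-instances give a circuit whose range is small for a computational reason.

\begin{definition}\label{d:gap}
A promise problem has a \emph{range gap} if there are a polynomial $p$ and a polynomial-time map from strings $x$ to a Boolean circuit $C_x$ and a positive integer $K_x$ such that:
\begin{enumerate}
\item If $x$ is a yes-instance, then $|\Range(C_x)|\ge K_x$.
\item If $x$ is a no-instance, then some circuit $D$ of size at most $p(|x|)$, on a uniformly random input, outputs each element of $\Range(C_x)$ with probability at least $(1+1/p(|x|))/K_x$.
\end{enumerate}
\end{definition}

The circuit $D$ only has to exist. It may depend on a hidden isomorphism or on a short lattice vector.

\begin{theorem}\label{t:generic}
For every $\varepsilon>0$, every promise problem with a range gap has $\MA$ proofs with advice $n^\varepsilon$ on a polynomially gapped set.
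\end{theorem}

\begin{theorem}\label{t:apps}
The following problems have a range gap, and hence satisfy the conclusion of Theorem~\ref{t:generic}.
\begin{enumerate}
\item Deciding that two points lie in different orbits of an explicit finite group action. This includes graph non-isomorphism and, over any fixed finite field, code non-equivalence and tensor non-isomorphism.
\item The complement of $\mathrm{GapSVP}_\gamma$ in dimension $\nu$, for $\gamma=\kappa\sqrt{\nu/\log\nu}$ and any fixed $\kappa>0$.
\item Deciding that a circuit is injective, given that otherwise each of its outputs has at least two preimages.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:generic} rests on a protocol for certifying incompressibility. Call $G\colon\bits^*\to\bits^*$ \emph{stretching} if it is computable in polynomial time and $|G(z)|=|z|+1$ for all $z$. Let $L$ be the $\PSPACE$-complete language of Trevisan and Vadhan (Theorem~\ref{t:tv}), and let $L_i$ be its characteristic function on $\bits^i$.

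\begin{theorem}\label{t:certify}
For every stretching $G$ there are a constant $a$ and a probabilistic verifier $W$ running in time $\mathrm{poly}(s)$ such that, for all integers $s\ge2$ and $0\le\ell\le s$, at least one of the following holds.
\begin{enumerate}
\item Each of $L_0,\dots,L_\ell$ has a circuit of size at most $s^a$.
\item There is a string $\beta$ of length at most $\ell+O(\log s)$ with two properties. First, $W(1^s,\beta,y,\pi)$ accepts some pair $(y,\pi)$ with probability at least $2/3$. Second, if $|y|\le s$ or $y\in\Range(G)$, then it accepts with probability at most $1/3$ for every $\pi$.
\end{enumerate}
\end{theorem}

\subsection{Related Work}

Klivans and van Melkebeek \cite{KvM02} and Miltersen and Vinodchandran \cite{MV05} derandomize $\AM$ under hardness assumptions against SAT-oracle and nondeterministic circuits, respectively. Lu \cite{Lu01} gave an unconditional subexponential-time nondeterministic algorithm for graph non-isomorphism that appears correct, infinitely often, to efficient adversaries. For graphs, the subexponential bounds from this line of work are superseded by \cite{Bab16}. For lattices, Aggarwal et al.\ \cite{ABB23} study proof systems with superpolynomial verification time. Our verifier runs in polynomial time, and its guarantee is for worst-case inputs.

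The closest work on the isomorphism side is by Allender, Grochow, van Melkebeek, Moore and Morgan \cite{AGM18}. They reduce isomorphism problems to computing time-bounded Kolmogorov complexity, by showing that tuples drawn from a single orbit can be compressed almost optimally. Lemma~\ref{l:encode} is a version of their Encoding Lemma, and they also use Erd\H{o}s--R\'enyi generators \cite{ER65} for this purpose. Their algorithm obtains complexities from an oracle. We have no oracle, so Merlin must prove a complexity lower bound.

Finding a string outside the range of $G$ is an instance of Range Avoidance. Je\v{r}\'abek \cite{Jer04} and Korten \cite{Kor21} reduce this problem, with an $\mathsf{NP}$ oracle, to finding a hard truth table. Their reduction uses the tree of Goldreich, Goldwasser and Micali \cite{GGM86}, and so do we. Chen, Li and Liang \cite{CLL25} construct hard truth tables by Arthur--Merlin protocols with short advice, and there Arthur still speaks first. Ren and Williams \cite{RW26} solve Range Avoidance infinitely often with one advice bit and adaptive queries to a promise-$\MA$ oracle. That algorithm relies on negative oracle answers, which Merlin cannot prove.

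Several other ingredients are standard. Checking circuits for $L$ one length at a time goes back to \cite{IW01,TV07}. Using advice to name a length at which $L$ has the right complexity is due to Santhanam \cite{San09}. Carrying out a win-win argument separately at each length, so that the successful lengths are polynomially gapped, is a technique of Oliveira and Santhanam \cite{OS17}.

\subsection{Techniques}

\noindent\textbf{Theorem~\ref{t:generic}} (Replacing the challenge). In the Goldwasser--Sipser protocol, Merlin shows that a set is large by finding an element of it that hashes to a random target. We let Merlin pick the hash function, but require him to hit every block of a long string $y$. If the set is large, he can do so for every $y$. On a no-instance, each element of the set has a short description, so any $y$ on which he succeeds is compressible. It therefore suffices that $y$ be incompressible. The decompressor is deterministic, which is why we need no hardness against nondeterministic circuits.

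\medskip
\noindent\textbf{Theorem~\ref{t:certify}} (Certifying incompressibility). A string of $s$ bits describes an exponentially long table: apply $G$ until the length doubles, split the result in two, and recurse on each half. If $L_i$ is close to such a table, it has small circuits. Otherwise there is a subcube on which $L_i$ has no such description, although both of its halves do. On that subcube the shortest description has a length $m$ with $s<m\le2s$, and \emph{every} description of length $m$ lies outside the range of $G$. Merlin sends one of them. Arthur checks it by sampling, which is possible because the shorter slices of $L$ have small circuits. Sampling only estimates the error of a description, so we let the permitted error grow slightly each time the description loses a bit.

\medskip
\noindent\textbf{Theorem~\ref{t:apps}} (Applications). For group actions and lattices, we adapt the sets used in the known $\AM$ protocols and construct the circuit $D$ of Definition~\ref{d:gap}.

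\subsection{The Role of the Advice}

The verifier is explicit and has two modes. In the first, Merlin supplies circuits for $L$. This mode is always sound, and it is complete when those circuits are small. In the second, the advice names a subcube and a length $m$, and asserts that no shorter description exists. This assertion is the only thing Arthur takes on trust, and it does not depend on the instance.

For each large $N$, either the second mode works at length $N$ or the first works at a polynomially smaller length. We do not know which, and this is the source of the gaps. The question of whether graph non-isomorphism is in $\MA$ remains open.

\section{Preliminaries}

\subsection{Basic Definitions and Notation}

Logarithms are in base $2$. The size of a circuit counts its inputs, outputs and wires. We identify $\bits^M$ with $\F_2^M$. Two functions on $\bits^i$ are \emph{$\delta$-close} if they differ on at most a $\delta$ fraction of inputs.

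\subsection{Technical Results}

\begin{theorem}[Trevisan and Vadhan {\cite[Theorem 4.3]{TV07}}]\label{t:tv}
There are a $\PSPACE$-complete language $L$ and an integer $c\ge1$ such that the following hold with $\delta_i=(i+2)^{-c}$.
\begin{enumerate}
\item \emph{(Downward self-reduction.)} A deterministic polynomial-time algorithm computes $L(x)$ using queries to $L$ on strings shorter than $x$.
\item \emph{(Self-correction.)} A probabilistic polynomial-time algorithm, given $x\in\bits^i$ and an oracle that is $\delta_i$-close to $L_i$, outputs $L(x)$ with probability at least $2/3$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:eval}
There is a probabilistic polynomial-time algorithm $\Eval$ that takes circuits $B_0,\dots,B_{i-1}$, where $B_j$ has $j$ inputs, a string $x$ with $|x|\le i$, and $1^t$, and outputs $0$, $1$ or $\bot$. For any circuits, it outputs $1-L(x)$ with probability at most $2^{-t}$. If $B_j$ computes $L_j$ for every $j$, it outputs $L(x)$ with probability at least $1-2^{-t}$.
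\end{lemma}

\begin{proof}
To \emph{evaluate} a string, run the downward self-reduction and answer each query of length $j$ by self-correcting $B_j$. For $j=0,\dots,i-1$ in turn, $\Eval$ evaluates $\lceil(t+1)/\delta_j\rceil$ random strings of length $j$, and outputs $\bot$ if a result disagrees with $B_j$. If all tests pass, it evaluates $x$ and outputs the result. The self-corrector is amplified so that, except with total probability $2^{-t-1}$, it answers correctly in every call to a circuit $B_j$ that is $\delta_j$-close to $L_j$.

Suppose this event holds. If every $B_j$ is $\delta_j$-close to $L_j$, all evaluations are correct. The output is then $L(x)$ or $\bot$, and it is $L(x)$ if the circuits are exact. Otherwise let $j$ be least such that $B_j$ is not $\delta_j$-close. The evaluations in its test are correct, and the sample misses every error of $B_j$ with probability at most $e^{-(t+1)}$.
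\end{proof}

The next lemma is the doubling argument of \cite{ER65}.

\begin{lemma}\label{l:cover}
Let a finite group act transitively on a set $O$ with $|O|\le2^M$, where $M\ge1$. Let $A\subseteq O$ and $k\ge0$ satisfy $2^k|A|\ge M|O|$. Then there are group elements $g_1,\dots,g_k$ such that every point of $O$ equals $g_k^{e_k}\cdots g_1^{e_1}\cdot z$ for some $e\in\bits^k$ and $z\in A$.
\end{lemma}

\begin{proof}
Suppose $A'\subseteq O$ misses a fraction $\mu$ of $O$. For a uniformly random $g$, each point lies outside $gA'$ with probability $\mu$. Hence for some $g$, the set $A'\cup gA'$ misses a fraction at most $\mu^2$. Starting from $A$ and repeating $k$ times, we miss a fraction at most $(1-|A|/|O|)^{2^k}\le e^{-M}<1/|O|$.
\end{proof}

\begin{lemma}[cf.\ \cite{ADM99}]\label{l:onto}
If $R\subseteq\F_2^M$ and $|R|\ge M2^m$, where $M,m\ge1$, then some linear map $H\colon\F_2^M\to\F_2^m$ satisfies $H(R)=\F_2^m$.
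\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:cover} to $\F_2^M$ acting on itself, with $A=R$ and $k=M-m$. This gives a subspace $U$ of dimension at most $M-m$ with $R+U=\F_2^M$. Let $H$ be any surjective linear map that vanishes on $U$.
\end{proof}

\begin{lemma}[cf.\ \cite{AGM18}]\label{l:encode}
Let $D$ be a circuit with $M$ outputs, let $0<\theta\le1$, and put
\[
k=\lceil\log(1/\theta)\rceil+1+\lceil\log(M+1)\rceil .
\]
There is a circuit $F$ with $k$ inputs and size $\mathrm{poly}(|D|,k)$ whose range contains every string that $D$ outputs with probability at least $\theta$.
\end{lemma}

\begin{proof}
Let $D$ have $r$ inputs, and let $j=\lceil\log(1/\theta)\rceil+1$. The values of a uniformly random affine map $\phi\colon\F_2^j\to\F_2^r$ are uniform and pairwise independent. By Chebyshev's inequality, its image misses a fixed set of density at least $\theta$ with probability at most $1/(\theta2^j)\le1/2$. At most $2^M$ strings are to be covered. By a union bound, there are maps $\phi_0,\dots,\phi_M$ such that each of these strings equals $D(\phi_b(z))$ for some $b$ and $z$. Let $F(b,z)=D(\phi_b(z))$, treating an index $b>M$ as $0$.
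\end{proof}

\section{Merlin--Arthur Proofs from Incompressible Strings}

\subsection{Conditional Proofs}

We first show that an incompressible string can take the place of Arthur's challenge.

\begin{lemma}\label{l:conditional}
There is a stretching function $G$ with the following property. For every promise problem with a range gap, there are a polynomial $s(n)\ge n$ and a deterministic verifier $A$ running in time $\mathrm{poly}(n,|y|)$ such that, whenever $|x|\le n$ and $|y|>s(n)$:
\begin{enumerate}
\item If $x$ is a yes-instance, then $A(1^n,x,y,w)$ accepts for some $w$.
\item If $x$ is a no-instance and $A(1^n,x,y,w)$ accepts for some $w$, then $y\in\Range(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle$ for a self-delimiting encoding. For a circuit $F$ with $k\ge1$ inputs, a string $r$, and $z_1,\dots,z_u\in\bits^k$, define
\[
E\big(\langle F\rangle\langle r\rangle z_1\cdots z_u\big)=F(z_1)\cdots F(z_u)\,r .
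\]
On other inputs $E$ outputs the empty string. Let $G(z)=E(z')$ if $z$ has the form $z'10^j$ and $|E(z')|=|z|+1$, and let $G(z)=0^{|z|+1}$ otherwise. Then $G$ is stretching, and
\begin{equation}\label{e:compress}
y=E(z')\ \text{ and }\ |z'|\le|y|-2\quad\Longrightarrow\quad y\in\Range(G).
\end{equation}

\emph{The verifier.} Increase the polynomial in Definition~\ref{d:gap} so that it is nondecreasing and $p=p(n)\ge\max(n,64)$ bounds the size of $C_x$. Pad the outputs of $C_x$ and $D$ to exactly $p$ bits. Write $K=K_x$. If $K=1$, then $x$ cannot be a no-instance, and $A$ accepts. If $K>2^p$, then $x$ cannot be a yes-instance, and $A$ rejects. Otherwise put
\[
t=p^2,\qquad M=tp,\qquad m=\lfloor\log K^t\rfloor-\lceil\log M\rceil ,
\]
so that $1\le m\le M$. Let $R=\Range(C_x)^t\subseteq\F_2^M$. Split $y$ as $y_1\cdots y_u\,r$, where each $y_j$ has $m$ bits and $|r|<m$.

The witness consists of a linear map $H\colon\F_2^M\to\F_2^m$ and, for each $j\le u$, a list of $t$ inputs to $C_x$. The verifier applies $C_x$ to the $j$th list to obtain an element $v_j\in R$. It accepts if $H(v_j)=y_j$ for every $j$.

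\emph{Yes-instances.} Here $|R|\ge K^t\ge M2^m$. By Lemma~\ref{l:onto}, some $H$ maps $R$ onto $\F_2^m$, so a witness exists for every $y$.

\emph{No-instances.} Running $t$ independent copies of $D$ outputs each element of $R$ with probability at least $\theta=((1+1/p)/K)^t$. Since $\log(1+1/p)\ge1/p$, we have $\log(1/\theta)\le t\log K-p$. Lemma~\ref{l:encode} gives a circuit $F$ of size $\mathrm{poly}(n)$ whose range contains $R$ and whose number of inputs $k$ satisfies
\[
k<t\log K-p+\log(M+1)+3 .
\]
Also $m>t\log K-\log M-2$. As $M=p^3$ and $p\ge64$,
\[
m-k>p-5-2\log(M+1)>0 .
\]
Suppose $A$ accepts. Then each $y_j$ equals $H(F(z_j))$ for some $z_j\in\bits^k$. Thus $y=E(z')$ for $z'=\langle H\circ F\rangle\langle r\rangle z_1\cdots z_u$. The length of $\langle H\circ F\rangle\langle r\rangle$ is at most $q(n)$, for a polynomial $q$ that depends only on the problem. Define $s(n)=(q(n)+2)M$. Then $u\ge q(n)+2$, and
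\[
|z'|\le q(n)+u(m-1)\le|y|-2 .
\]
By \eqref{e:compress}, $y\in\Range(G)$.
\end{proof}

\subsection{Certifying Incompressibility}

\begin{proof}[Proof of Theorem~\ref{t:certify}]
\emph{Descriptions of tables.} For a string $z$ with $s\le|z|\le2s$, apply $G$ to $z$ exactly $2s-|z|$ times and split the result into halves $z^{(0)},z^{(1)}\in\bits^s$. Define
\[
T_z(bw)=T_{z^{(b)}}(w)\qquad(b\in\bits,\ w\in\bits^*).
\]
When $|z|=s$, define the value of $T_z$ on the empty string to be the first bit of $z$. The bit $T_z(w)$ is computable in time $\mathrm{poly}(s,|w|)$. Moreover,
\begin{equation}\label{e:same}
s\le|z'|<2s\quad\Longrightarrow\quad T_{G(z')}=T_{z'}\ \text{ on nonempty strings.}
\end{equation}

Call a length $i$ \emph{easy} if for some $z\in\bits^s$ the restriction of $T_z$ to $\bits^i$ is $\delta_i$-close to $L_i$. Length $0$ is easy. If $i\le s$ is easy, run the self-corrector on $T_z$, reduce its error below $2^{-i}$, and fix its coins. This gives a circuit for $L_i$ of size at most $s^a$, where $a$ depends only on $G$. So if every $i\le\ell$ is easy, the first item holds. From now on, let $i\le\ell$ be the least length that is not easy. Then $L_0,\dots,L_{i-1}$ have circuits of size at most $s^a$.

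\emph{A critical subcube.} Let $\eta=\delta_i/(is)$. For a string $u$ with $|u|\le i$, put $d=i-|u|$ and
\[
\err(z,u)=\Pr_{w\in\bits^d}\big[T_z(w)\ne L(uw)\big],\qquad\tau(d,m)=\eta\,(ds+s-m).
\]
We use these for $s\le m\le2s$ when $d\ge1$, and only for $m=s$ when $d=0$. Call $(u,m)$ \emph{feasible} if $\err(z,u)\le\tau(d,m)$ for some $z\in\bits^m$.

If $|u|=i$, then $(u,s)$ is feasible, since we can take $z$ with first bit $L(u)$. If $u$ is empty, then $(u,s)$ is infeasible, because $\tau(i,s)=\delta_i$ and $i$ is not easy. Fix a longest $u$ for which $(u,s)$ is infeasible. Then $d\ge1$, and both $(u0,s)$ and $(u1,s)$ are feasible, say through $z_0$ and $z_1$. Their concatenation satisfies
\[
\err(z_0z_1,u)=\tfrac12\err(z_0,u0)+\tfrac12\err(z_1,u1)\le\tau(d-1,s)=\tau(d,2s).
\]
Hence $(u,2s)$ is feasible. Let $m$ be least such that $(u,m)$ is feasible. Then $s<m\le2s$. Write $\tau=\tau(d,m)$. We have two facts:
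\begin{itemize}
\item[(a)] Some $y\in\bits^m$ has $\err(y,u)\le\tau$.
\item[(b)] Every $y\in\bits^m\cap\Range(G)$ has $\err(y,u)>\tau+\eta$.
\end{itemize}
Fact (a) is the feasibility of $(u,m)$. For (b), let $y=G(z')$, so that $|z'|=m-1\ge s$. By \eqref{e:same}, $\err(y,u)=\err(z',u)$. Since $(u,m-1)$ is infeasible, this exceeds $\tau(d,m-1)=\tau+\eta$.

\emph{The verifier.} The advice $\beta$ encodes $(i,u,m)$ in at most $\ell+O(\log s)$ bits. The proof $\pi$ consists of circuits $B_0,\dots,B_{i-1}$ of size at most $s^a$. The verifier rejects unless $|y|=m$. It samples $Q=\lceil8/\eta^2\rceil$ independent strings $w\in\bits^d$, and runs $\Eval$ on each $uw$ with $t=\lceil\log(10Q)\rceil$. It rejects if any answer is $\bot$. Otherwise it accepts if and only if the answers disagree with $T_y(w)$ on at most a $\tau+\eta/2$ fraction of the samples. Since $i\le s$, the running time is $\mathrm{poly}(s)$.

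By Hoeffding's inequality, the fraction of samples with $T_y(w)\ne L(uw)$ is within less than $\eta/2$ of $\err(y,u)$, except with probability at most $2e^{-4}<1/10$. Take $y$ as in (a), with correct circuits. By Lemma~\ref{l:eval}, all answers are correct with probability at least $9/10$, so the verifier accepts with probability at least $4/5$.

Now take $y\in\bits^m\cap\Range(G)$, with arbitrary circuits. By (b), acceptance requires either a sampling deviation of at least $\eta/2$ or a wrong bit from $\Eval$. This has probability at most $1/5$. Strings with $|y|\le s$ are always rejected.
\end{proof}

\subsection{Unconditional Proofs}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
We may assume $\varepsilon<1$. Take $G$, $s(\cdot)$ and $A$ from Lemma~\ref{l:conditional}, and take $a$ and $W$ from Theorem~\ref{t:certify} for this $G$. Fix an integer $a'$ with $s(n)^a\le n^{a'}$ for all $n\ge2$.

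The language $\{x:|\Range(C_x)|\ge K_x\}$ is in $\PSPACE$ and contains every yes-instance. It contains no no-instance, because the probabilities in Definition~\ref{d:gap} sum to at most $1$. So there is an integer $e\ge1$ such that, for $n\ge2$, this language is decidable on inputs of length at most $n$ in time $n^e$ with an oracle for $L$. Put
\[
k=\lceil5e/\varepsilon\rceil,\qquad b=a'k .
\]
The first bit of the advice selects one of two modes.

\medskip
\noindent\emph{Mode 0.} Merlin sends circuits $B_0,\dots,B_{n^e-1}$ of size at most $n^b$. Arthur runs the oracle algorithm, answers its queries by $\Eval$ with $t=\lceil\log(3n^e)\rceil$, and rejects on $\bot$. By Lemma~\ref{l:eval} and a union bound, this mode is sound for every $n$. It is complete whenever $L_0,\dots,L_{n^e-1}$ have circuits of size at most $n^b$.

\medskip
\noindent\emph{Mode 1.} The rest of the advice is a string $\beta$. Merlin sends $(y,\pi,w)$. Arthur accepts if both $W(1^{s(n)},\beta,y,\pi)$ and $A(1^n,x,y,w)$ accept.

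Suppose $\beta$ is as in the second item of Theorem~\ref{t:certify} with $s=s(n)$. For a yes-instance, Merlin takes a pair $(y,\pi)$ that $W$ accepts with probability at least $2/3$. Then $|y|>s(n)$, and Lemma~\ref{l:conditional} supplies $w$. For a no-instance, $A$ rejects unless $|y|\le s(n)$ or $y\in\Range(G)$, and in those cases $W$ accepts with probability at most $1/3$. So with this advice the mode is sound and complete.

\medskip
Let $\mathcal N$ be the set of $n$ for which some advice of length at most $n^\varepsilon$ makes the verifier sound and complete on all inputs of length at most $n$. Let $\alpha_n$ be such advice for $n\in\mathcal N$, and let $\alpha_n=0$ otherwise. The conditions of Definition~\ref{d:proofs} hold. It remains to show that $\mathcal N$ is polynomially gapped.

Let $n$ be large, put $N=n^k$, and apply Theorem~\ref{t:certify} with $s=s(N)$ and $\ell=\lfloor N^{\varepsilon/2}\rfloor$. Note that $n^e\le\ell\le s$.
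\begin{itemize}
\item If the first item holds, then $L_0,\dots,L_{n^e}$ have circuits of size at most $N^{a'}=n^b$. Mode 0 works at length $n$, so $n\in\mathcal N$.
\item If the second item holds, then Mode 1 works at length $N$ with $\ell+O(\log N)\le N^\varepsilon$ bits of advice, so $N\in\mathcal N$.
\end{itemize}
Hence $\mathcal N$ contains $n$ or $n^k$.
\end{proof}

\begin{remark}
The gaps disappear at either extreme. If $L_i$ requires circuits of size $i^{\omega(1)}$ for all large $i$, then Mode 1 works at every large length. If $L$ has polynomial-size circuits, then Mode 0 works at every length once $b$ is large enough.
\end{remark}

\section{Applications}

We now prove Theorem~\ref{t:apps}. Its third item is immediate: for a circuit $C$ with $r$ inputs, take $C_x=D=C$ and $K_x=2^r$. The other two items are Propositions~\ref{p:orbits} and~\ref{p:lattice}. Theorem~\ref{t:gni} follows from Proposition~\ref{p:orbits} and Theorem~\ref{t:generic}.

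\subsection{Isomorphism Problems}

Consider a family of finite groups $\Gamma$ acting on finite sets $X$, indexed by size parameters given in unary. Call the family \emph{explicit} if group elements and points have unique encodings of polynomial length, and the following are computable in polynomial time: membership in $\Gamma$ and in $X$, the identity element, the product, the action, and the order $|\Gamma|$.

Examples are the symmetric group acting on adjacency matrices, monomial matrices acting on linear codes given in reduced row echelon form, and a product of three general linear groups acting on $3$-tensors.

\begin{proposition}\label{p:orbits}
For every explicit family, the problem of deciding that $x_0,x_1\in X$ lie in different orbits has a range gap.
\end{proposition}

\begin{proof}
Let $O_0,O_1$ be the orbits of $x_0,x_1$, and let
\[
S=\Stab(x_0)\times\Stab(x_1)\times(O_0\cup O_1)^2 .
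\]
This set is the range of a circuit that we can construct in polynomial time. On input $(f_0,f_1,g,b,g',b')$, the circuit checks that $f_0,f_1,g,g'\in\Gamma$ and that $f_j$ fixes $x_j$ for $j=0,1$. It then outputs $(f_0,f_1,g\cdot x_b,g'\cdot x_{b'})$. If a check fails, it outputs $(1,1,x_0,x_0)$. Let $w$ be its output length. Take $C_x$ to be $w$ parallel copies, so that its range is $S^w$, and take $K_x=(4|\Gamma|^2)^w$.

If the orbits differ, the orbit-stabilizer theorem gives
\[
|S|=|\Gamma|^2\,\frac{(|O_0|+|O_1|)^2}{|O_0||O_1|}\ge4|\Gamma|^2 ,
\]
and so $|S^w|\ge K_x$.

If the orbits coincide, then $|S|=|\Gamma|^2$, and the group $(\Stab(x_0)\times\Stab(x_1)\times\Gamma\times\Gamma)^w$ acts transitively on $S^w$. Apply Lemma~\ref{l:cover} with $O=S^w$, $M=w^2$, $A$ a single point $z$, and $k=\lceil\log(w^2|S^w|)\rceil$. Let $D$ map $e\in\bits^k$ to $g_k^{e_k}\cdots g_1^{e_1}\cdot z$, with $z$ and the $g_j$ hardwired. This circuit has polynomial size. It outputs each element of $S^w$ with probability at least
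\[
2^{-k}\ge\frac1{2w^2|\Gamma|^{2w}}=\frac{4^w}{2w^2K_x}\ge\frac2{K_x}. \qedhere
\]
\end{proof}

\subsection{Short Vectors in Lattices}

An instance of $\mathrm{GapSVP}_\gamma$ consists of a basis of a full-rank lattice $\Lambda\subseteq\mathbb Z^\nu$ and a positive integer $\Delta$. Write $\lambda_1$ for the Euclidean length of a shortest nonzero vector of $\Lambda$. In the complementary problem, yes-instances have $\lambda_1>\gamma\Delta$ and no-instances have $\lambda_1\le\Delta$. The geometry below is that of Goldreich and Goldwasser \cite{GG00}.

\begin{proposition}\label{p:lattice}
For every fixed $\kappa>0$ and $\gamma=\kappa\sqrt{\nu/\log\nu}$, the complement of $\mathrm{GapSVP}_\gamma$ has a range gap.
\end{proposition}

\begin{proof}
In bounded dimension we solve the instance in polynomial time and output a constant circuit, with $K_x=1$ for yes and $K_x=2$ for no. So assume $\nu$ is large. After scaling $\Lambda$ and $\Delta$ by $\nu^3$, we have $\Delta=\nu^3\sigma$ for an integer $\sigma$. Compute an integer $\rho$ with $\gamma\nu^3/8\le\rho\le\gamma\nu^3/4$, and let
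\[
B=\big\{\sigma a+b:\ a\in\mathbb Z^\nu,\ \|a\|\le\rho,\ b\in\{0,\dots,\sigma-1\}^\nu\big\}.
\]
Since $\rho\le\mathrm{poly}(\nu)$, dynamic programming computes $|B|$, and the $j$th point of $B$ in a fixed order, in polynomial time. Let $K_x=|B|$. Let $C_x$ map $j$ to the $j$th point of $B$, reduced into the fundamental parallelepiped of the basis. Out-of-range indices are treated as the first index. Thus $\Range(C_x)$ has one element for each coset of $\Lambda$ that meets $B$.

The body $\widetilde B=B+[0,1)^\nu$ contains the ball of radius $r=\sigma(\rho-\sqrt\nu)$ about the origin. It is contained in the ball of radius $r'=\sigma(\rho+\sqrt\nu)$. For large $\nu$,
\[
2r'\le\gamma\Delta,\qquad(r'/r)^\nu\le2,\qquad\gamma/9\le r/\Delta\le\gamma/4 .
\]
If $\lambda_1>\gamma\Delta$, then distinct points of $B$ lie in distinct cosets, so $|\Range(C_x)|=K_x$.

Now suppose $v\in\Lambda$ and $0<\|v\|\le\Delta$. Since $v$ is integral,
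\[
\mu:=\frac{|B\cap(B+v)|}{|B|}=\frac{\vol(\widetilde B\cap(\widetilde B+v))}{\vol(\widetilde B)}.
\]
Consider the cylinder centered at $v/2$ with axis parallel to $v$, height $\Delta$ and radius $\sqrt{r^2-\Delta^2}$. Each of its points is within distance $r$ of both $0$ and $v$, so it lies in the intersection. Let $\omega_\nu$ be the volume of the unit ball, and recall that $\omega_\nu\le2\omega_{\nu-1}$. Then $\vol(\widetilde B)\le4\omega_{\nu-1}r^\nu$, and
\[
\mu\ge\frac{\Delta}{4r}\Big(1-\frac{\Delta^2}{r^2}\Big)^{(\nu-1)/2}\ge\frac1\gamma\,e^{-81\nu/\gamma^2}\ge\nu^{-O(1)} .
\]

The circuit $D$ has $v$ hardwired. It draws a uniform $z\in B$. If $z-v\in B$, it discards $z$ and draws once more. It outputs the reduction of the point it kept. Every coset that meets $B$ contains a point $z\in B$ with $z-v\notin B$, obtained by subtracting $v$ repeatedly. Such a point is kept with probability $(1+\mu)/|B|$. With polynomially many random bits per draw, this probability is still at least $(1+\mu/2)/K_x$, as required.
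\end{proof}

\section{Further Directions}

\begin{enumerate}
\item Can the advice be removed, or reduced to $O(\log n)$ bits? Most of it names the critical subcube in the proof of Theorem~\ref{t:certify}. It would be enough to find such a subcube with a shorter name.

\item Can Theorem~\ref{t:gni} be made to hold at every length? Our argument treats graph isomorphism as an arbitrary problem in $\PSPACE$ and makes no use of Babai's algorithm.

\item Does Theorem~\ref{t:generic} extend to $\mathsf{SZK}$, or to all of $\AM$? Definition~\ref{d:gap} requires every element of the range to be likely under some small sampler. Without this, Merlin could use rare elements, which we do not know how to compress deterministically.
\end{enumerate}

\end{document}
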